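# $\aleph_{\omega+1}$ cannot become $\aleph_2$: preserved successors and Chang's Conjecture at singular cardinals

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove in ZFC that the Chang conjectures $(\aleph_{\omega+1},\aleph_\omega)\twoheadrightarrow(\aleph_2,\aleph_1)$ and $(\aleph_{\omega+1},\aleph_\omega)\twoheadrightarrow(\aleph_3,\aleph_2)$ are false. We also prove that $\aleph_{\omega+1}$ cannot become $\aleph_2$ in any outer model, answering a 1990 question of Bukovský and Copláková-Hartová. Both results follow from a general theorem: if $\lambda$ is any infinite cardinal and $\lambda^+$ remains a cardinal in an outer model, then $\operatorname{cf}\lambda=\operatorname{cf}|\lambda|$ in that model. No assumption on cardinal arithmetic is made.

## 1. Introduction

For infinite cardinals $\mu<\lambda$, Chang's Conjecture $(\lambda^+,\lambda)\twoheadrightarrow(\mu^+,\mu)$ says that every structure on $\lambda^+$ in a countable language has an elementary substructure $X$ with $|X|=\mu^+$ and $|X\cap\lambda|=\mu$.

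Many instances are consistent relative to large cardinals. Levinski, Magidor and Shelah [LMS] obtained $(\aleph_{\omega+1},\aleph_\omega)\twoheadrightarrow(\aleph_1,\aleph_0)$. Eskew and Hayut [EH1] obtained, in a single model, all instances in which $\lambda$ is a successor cardinal. They describe the first of the following problems as completely open. The second was raised by Bukovský and Copláková-Hartová [BC]. See [LL] for a recent account of both.

1. Is $(\aleph_{\omega+1},\aleph_\omega)\twoheadrightarrow(\aleph_{n+1},\aleph_n)$ consistent for $n=1$ or $n=2$?
2. Can there be transitive models $V\subseteq W$ of ZFC with $\aleph_{\omega+1}^V=\aleph_2^W$?

### Previous results

Suppose that $\lambda$ is a cardinal of $V$, that $(\lambda^+)^V$ remains a cardinal in $W\supseteq V$, and that $W\models\operatorname{cf}\lambda\ne\operatorname{cf}|\lambda|$. Shelah [S1, Ch. XIII, Lemma 4.9] proved that $\lambda$ cannot be regular in $V$. For singular $\lambda$, Cummings [C] found several necessary conditions. For example, $V$ has no good scale at $\lambda$, and $W$ is not a $\lambda^+$-c.c. extension of $V$.

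The following was known about the two problems.

- Shelah's club guessing and pcf theory refute $(\aleph_{\omega+1},\aleph_\omega)\twoheadrightarrow(\aleph_{n+1},\aleph_n)$ and $\aleph_{\omega+1}^V=\aleph_{n+1}^W$ for $n\ge3$ (see [EH1, LL]).
- Under GCH, $(\lambda^+,\lambda)\twoheadrightarrow(\mu^+,\mu)$ implies $\operatorname{cf}\mu\le\operatorname{cf}\lambda$. Eskew and Hayut [EH2] note that the consistency of contrary cases is unknown.
- Sharon and Viale [SV] proved that Martin's Maximum refutes $(\lambda^+,\lambda)\twoheadrightarrow(\aleph_2,\aleph_1)$ for singular $\lambda$.
- Lambie-Hanson and Larson [LL] proved that a strongly increasing $\omega_2$-sequence in $\omega^\omega$ can consistently exist. So the obstruction that they use for $n\geq 3$ cannot settle $n=1$.

### New results

We work in ZFC. Cardinalities, cofinalities and successors without a superscript are computed in the ambient universe. Let ZFC\* be a fixed, sufficiently large finite fragment of ZFC.

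**Theorem A.** *Let $N$ be a transitive model of* ZFC\* *and let $\lambda$ be an infinite cardinal of $N$. If $(\lambda^+)^N$ is a cardinal, then $\operatorname{cf}\lambda=\operatorname{cf}|\lambda|$.*

Thus Shelah's theorem on regular cardinals holds for all infinite cardinals, and both problems have negative answers.

**Corollary B.** *Let $V\subseteq W$ be transitive models of* ZFC *and let $\lambda$ be an infinite cardinal of $V$. If $(\lambda^+)^V$ is a cardinal of $W$, then $W\models\operatorname{cf}\lambda=\operatorname{cf}|\lambda|$.*

*In particular, if $\aleph_{\omega+1}^V$ is a cardinal of $W$, then it is $\aleph_1^W$ or $\aleph_{\omega+1}^W$. Every forcing that preserves $\aleph_1$ and collapses $\aleph_\omega$ also collapses $\aleph_{\omega+1}$.*

**Corollary C.** *If $(\lambda^+,\lambda)\twoheadrightarrow(\mu^+,\mu)$, then $\operatorname{cf}\mu\le\operatorname{cf}\lambda$. If the substructures can always be chosen to include $\operatorname{cf}\lambda$ as a subset, then $\operatorname{cf}\mu=\operatorname{cf}\lambda$. In particular,*
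$$(\aleph_{\omega+1},\aleph_\omega)\not\twoheadrightarrow(\aleph_{n+1},\aleph_n)\qquad\text{for all }1\le n<\omega .$$

This completes the classification of the relations $(\aleph_{\beta+1},\aleph_\beta)\twoheadrightarrow(\aleph_{\alpha+1},\aleph_\alpha)$ for countable $\alpha<\beta$. If $\beta$ is a limit and $\alpha$ is a successor, the relation is false by Corollary C. In every other case it can be forced from large cardinals, by [EH1] for successor $\beta$ and by [EH2] for limit $\beta$. In particular, the model of [EH1, §5] satisfies every instance with $\lambda\le\aleph_\omega$ that ZFC does not refute.

### Method

We cover each ordinal $x<\lambda^+$ by Skolem hulls of size less than $\lambda$. The order types of these pieces are ordinals below $\lambda$. A counterexample to Theorem A gives many ordinals $x$ whose pieces together have few order types. We show that the relevant part of a proper initial segment of a piece is covered by pieces of smaller order type. An induction along the few order types then bounds the number of such $x$.

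Section 2 carries out this induction abstractly. Section 3 uses it to solve the first problem, without pcf theory. Sections 4–6 prove the general results.

## 2. The rank lemma

**Lemma 2.1.** *Let $\rho$ be an infinite cardinal and $B$ a set of ordinals. Suppose that each $x\in B$ is assigned a family $\mathcal P_x$ of at most $\rho$ subsets of $x$. Call the members of these families pieces, and assume:*

- **(R1)** *$B\cap x\subseteq\bigcup\mathcal P_x$ for each $x\in B$.*
- **(R2)** *The set of order types of all pieces has size at most $\rho$.*
- **(R3)** *If $z$ is a piece and $v<w$ are in $z\cap B$, then $v\in z'$ for some $z'\in\mathcal P_w$ with $\operatorname{otp}z'<\operatorname{otp}z$.*

*Then $|B|\le\rho^+$.*

*Proof.* List the order types of the pieces in increasing order as $\langle\alpha_i:i<i^*\rangle$. By (R2), $i^*<\rho^+$. A piece has *rank* $i$ if its order type is $\alpha_i$.

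Say that $H:B\to\rho^+$ is *proper on* a set $z$ if
$$|\{v\in z\cap B:H(v)\le\varepsilon\}|\le\rho\quad\text{for every }\varepsilon<\rho^+ .$$
This property persists when $H$ is increased pointwise. If $H$ is proper on each of at most $\rho$ sets, then it is proper on their union.

We define functions $H_i:B\to\rho^+$ for $i\le i^*$, pointwise nondecreasing in $i$, so that $H_i$ is proper on every piece of rank less than $i$. Let $H_0=0$. At limit stages take pointwise suprema. These are below $\rho^+$ because $i^*<\rho^+$.

Suppose that $i<i^*$ and that $H_i$ has been defined. For $w\in B$ put
$$D(w)=\{v\in B: H_i(v)\le H_i(w)\text{ and }v\in z'\text{ for some }z'\in\mathcal P_w\text{ of rank}<i\}.$$
By the induction hypothesis, $|D(w)|\le\rho$. So we may define
$$H_{i+1}(w)=\max\{H_i(w),\ \operatorname{otp}D(w)\}<\rho^+ .$$

We must check that $H_{i+1}$ is proper on a piece $z$ of rank $i$. Fix $\varepsilon<\rho^+$. The set $\{w\in z\cap B:H_{i+1}(w)\le\varepsilon\}$ is the union, over $\eta\le\varepsilon$, of the sets
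$$Y_\eta=\{w\in z\cap B: H_i(w)=\eta\text{ and }H_{i+1}(w)\le\varepsilon\}.$$
If $w\in Y_\eta$, then $Y_\eta\cap w\subseteq D(w)$ by (R3), and so $\operatorname{otp}(Y_\eta\cap w)\le\varepsilon$. Hence $\operatorname{otp}Y_\eta\le\varepsilon+1$. The union of the $Y_\eta$ therefore has size at most $\rho$. This completes the recursion.

Let $H=H_{i^*}$. It is proper on every piece, so by (R1) it is proper on $B\cap x$ for every $x\in B$. Thus every proper initial segment of a fiber $H^{-1}\{\varepsilon\}$ has size at most $\rho$. Each of the $\rho^+$ fibers has order type at most $\rho^+$, and so $|B|\le\rho^+$. ∎

## 3. Chang's Conjecture at $\aleph_\omega$

Let $\mathfrak H=(H(\theta),\in,\lhd,\dots)$, where $\theta$ is regular and uncountable, $\lhd$ well-orders $H(\theta)$, and the dots stand for finitely many constants. For $p\subseteq H(\theta)$, let $\operatorname{Sk}(p)$ be the set of elements definable in $\mathfrak H$ from finitely many parameters in $p$. This is an elementary substructure of $\mathfrak H$. The next fact is standard.

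**Lemma 3.1.** *Let $\nu<\sigma$ be infinite cardinals in $\operatorname{Sk}(p)$, with $\sigma$ regular. Then each element of $\operatorname{Sk}(p\cup\nu)\cap\sigma$ lies below an element of $\operatorname{Sk}(p)\cap\sigma$.*

*Proof.* The given element is in the range of a function $h:\nu^n\to\sigma$ with $h\in\operatorname{Sk}(p)$ and $n<\omega$. Then $\sup(\operatorname{ran}h)+1\in\operatorname{Sk}(p)\cap\sigma$. ∎

For the rest of this section let $\lambda=\aleph_\omega$ and $\mathfrak H=(H(\lambda^{++}),\in,\lhd)$. For $\lambda<x<\lambda^+$, finite $s\subseteq\lambda$ and $k<\omega$, put
$$z(x,s,k)=x\cap\operatorname{Sk}(\{x\}\cup s\cup\omega_k).$$
This set has order type less than $\omega_{k+1}$. Hence
$$F(x,s)=\big(\operatorname{Sk}(\{x\}\cup s)\cap\lambda\big)\cup\{\operatorname{otp}z(x,s,k):k<\omega\}$$
is a countable subset of $\lambda$. Call $a\subseteq\lambda$ *$x$-closed* if $F(x,s)\subseteq a$ for every finite $s\subseteq a$.

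**Proposition 3.2.** *An infinite set $a\subseteq\lambda$ is $x$-closed for at most $|a|^+$ ordinals $x$.*

*Proof.* Let $B$ be the set of $x\in(\lambda,\lambda^+)$ for which $a$ is $x$-closed. We apply Lemma 2.1 with $\rho=|a|$ and
$$\mathcal P_x=\{z(x,s,k):s\in[a]^{<\omega},\ k<\omega\}.$$
Let $e_x:\lambda\to x$ be the $\lhd$-least bijection. Then $e_x[\omega_k]\subseteq z(x,\emptyset,k)$, which gives (R1). All order types of pieces lie in $a$, which gives (R2).

For (R3), let $z=z(x,s,k)\in\mathcal P_x$ and let $v<w$ be in $z\cap B$. Put
$$K=\operatorname{Sk}(\{x\}\cup s\cup\omega_k),\qquad M=\operatorname{Sk}(\{w\}\cup(a\cap K))\subseteq K .$$
Choose $A\in M$ of least cardinality with $v\in A$. The sets $e_w[\omega_m]$ belong to $M$ and cover $w$, so $|A|<\lambda$.

Suppose that $|A|=\omega_m$ with $m>k$. Take a bijection $g:\omega_m\to A$ in $M$. Then $g^{-1}(v)\in K\cap\omega_m$. By Lemma 3.1 there is
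$$\beta\in\operatorname{Sk}(\{x\}\cup s)\cap\omega_m\subseteq a\cap K$$
with $g^{-1}(v)<\beta$. Now $v\in g[\beta]\in M$, contrary to the minimality of $|A|$.

Thus $|A|\le\omega_k$. Choose a finite $s'\subseteq a\cap K$ with $A\in\operatorname{Sk}(\{w\}\cup s')$. Then $A\subseteq\operatorname{Sk}(\{w\}\cup s'\cup\omega_k)$, and hence
$$v\in z(w,s',k)\subseteq K\cap w=z\cap w .$$
Since $w\in z$, the piece $z(w,s',k)\in\mathcal P_w$ has smaller order type than $z$. ∎

**Theorem 3.3.** *$(\aleph_{\omega+1},\aleph_\omega)\not\twoheadrightarrow(\aleph_{n+1},\aleph_n)$ for $1\le n<\omega$.*

*Proof.* Suppose otherwise. Coding $F$ by countably many finitary functions, we obtain $X\subseteq\lambda^+$ such that $|X|=\aleph_{n+1}$, $|X\cap\lambda|=\aleph_n$, and $X\cap\lambda$ is $x$-closed for every $x\in X$ above $\lambda$.

Write $X\cap\lambda$ as a continuous increasing union $\bigcup_{\delta<\omega_n}a_\delta$ with $|a_\delta|=\aleph_{n-1}$. Since $\omega_n$ is regular and uncountable, for each such $x$ the set $a_\delta$ is $x$-closed for club many $\delta$. So a single $a_\delta$ is $x$-closed for $\aleph_{n+1}$ many $x$. This contradicts Proposition 3.2. ∎

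For general $\lambda$, the minimal set $A$ above could have singular cardinality. The next section supplies the tool that excludes this.

## 4. Three classical lemmas

The arguments in this section are not new. We include them because we need versions for ordinals that may fail to be cardinals.

**Lemma 4.1.** *Let $\lambda$ be an infinite limit ordinal, let $\mu=|\lambda|$, and suppose that $\operatorname{cf}\lambda\ne\operatorname{cf}\mu$. Let $\langle t_x:x<\mu^+\rangle$ be unbounded subsets of $\lambda$. Then there is $b\subseteq\lambda$ with $|b|<\mu$ such that $t_x\cap b$ is unbounded in $\lambda$ for $\mu^+$ many $x$.*

*Proof.* Write $\lambda$ as an increasing union $\bigcup_{j<\operatorname{cf}\mu}b_j$ with $|b_j|<\mu$. For each $x$, choose an unbounded $t'_x\subseteq t_x$ of order type $\operatorname{cf}\lambda$.

If $\operatorname{cf}\lambda<\operatorname{cf}\mu$, then some $b_j$ includes $t'_x$. If $\operatorname{cf}\lambda>\operatorname{cf}\mu$, then some $b_j$ contains $\operatorname{cf}\lambda$ many elements of $t'_x$. In either case $t_x\cap b_j$ is unbounded. A single $j$ works for $\mu^+$ many $x$. ∎

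Let $\langle\nu_i:i<\kappa\rangle$ be strictly increasing and cofinal in an infinite limit ordinal $\lambda$. Let $\vec f=\langle f_x:x<\Lambda\rangle$ be a sequence of functions on $\kappa$ with $\nu_i\le f_x(i)<\nu_{i+1}$ for all $i$.

Say that $x<\Lambda$ *dominates* $D\subseteq\Lambda$ if there is $i_0<\kappa$ such that $f_u(i)<f_x(i)$ for all $u\in D$ and all $i\ge i_0$. Following [LL], call $\vec f$ *strongly increasing* if:

- $x$ dominates $\{u\}$ whenever $u<x<\Lambda$;
- each nonzero limit $\gamma<\Lambda$ dominates some closed unbounded $C_\gamma\subseteq\gamma$.

In that case, if $x$ dominates $D$, then so does every larger ordinal below $\Lambda$. Being strongly increasing is upward absolute from transitive models. For $y\subseteq\lambda$, put
$$[y]=\{x<\Lambda: y\cap\operatorname{ran}f_x\text{ is unbounded in }\lambda\}.$$

**Lemma 4.2.** *If $\lambda$ is a singular cardinal, there is a strongly increasing sequence as above with $\kappa=\operatorname{cf}\lambda$ and $\Lambda=\lambda^+$.*

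*Proof.* Take the $\nu_i$ to be infinite cardinals. Write each $\gamma<\lambda^+$ as an increasing union $\bigcup_{i<\kappa}A^\gamma_i$ with $|A_i^\gamma|\le\nu_i$. If $\gamma$ is a nonzero limit, then $\operatorname{cf}\gamma<\lambda$, so we can arrange that some $A^\gamma_i$ includes a club in $\gamma$. Define recursively
$$f_\gamma(i)=\sup\big(\{\nu_i\}\cup\{f_u(i)+1:u\in A^\gamma_i\}\big).$$
Then $f_\gamma(i)<\nu_i^+\le\nu_{i+1}$, and $\gamma$ dominates each $A_i^\gamma$. ∎

We use Shelah's club guessing theorem ([S2, Ch. III]; see also [AM, §2]) in the following form. Let $\rho$ be an infinite cardinal and let $S=\{\delta<\rho^{+3}:\operatorname{cf}\delta=\rho^+\}$. Then there are clubs $c_\delta\subseteq\delta$ of order type $\rho^+$, for $\delta\in S$, such that every club in $\rho^{+3}$ includes some $c_\delta$.

The next proof is Shelah's standard application of this theorem. Compare [AM, §2] and [LL, §2].

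**Lemma 4.3.** *Let $\vec f$ be strongly increasing and let $\rho$ be an infinite cardinal. If $y\subseteq\lambda$ and $|y|\le\rho$, then $|[y]|\le\rho^{+3}$.*

*Proof.* Suppose that $Y\subseteq[y]$ has order type $\rho^{+4}$, and let $\gamma^*=\sup Y$. Fix $\langle c_\delta:\delta\in S\rangle$ as above.

Build a strictly increasing continuous sequence $\langle x_\xi:\xi\le\rho^{+3}\rangle$ below $\gamma^*$, starting with $x_0=0$. Given the sequence through $\xi$, put
$$D_{\delta,\xi}=\{x_\eta:\eta\in c_\delta,\ \eta\le\xi\}\qquad(\delta\in S).$$
Choose $x_{\xi+1}\in Y$ above $x_\xi$ so that it dominates every $D_{\delta,\xi}$ that is dominated by some ordinal below $\gamma^*$. The construction is possible because $\operatorname{cf}\gamma^*=\rho^{+4}$.

Let $\gamma=x_{\rho^{+3}}<\gamma^*$. The set $\{\xi<\rho^{+3}:x_\xi\in C_\gamma\}$ is a club, so it includes some $c_\delta$. For $\xi\in c_\delta$, the set $D_{\delta,\xi}\subseteq C_\gamma$ is dominated by $\gamma$, and hence by $x_{\xi+1}$.

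For $\xi\in c_\delta$, let $\xi'$ be the next element of $c_\delta$. Since $x_{\xi+1}\in[y]$ and $x_{\xi+1}\le x_{\xi'}$, we can choose $i_\xi<\kappa$ such that $\alpha_\xi=f_{x_{\xi+1}}(i_\xi)$ belongs to $y$ and
$$f_u(i_\xi)<\alpha_\xi\le f_{x_{\xi'}}(i_\xi)\qquad\text{for all }u\in D_{\delta,\xi}.$$

Let $\xi<\zeta$ be in $c_\delta$. If $i_\xi\ne i_\zeta$, then $\alpha_\xi$ and $\alpha_\zeta$ lie in disjoint intervals. If $i_\xi=i_\zeta$, then $\alpha_\xi\le f_{x_{\xi'}}(i_\zeta)<\alpha_\zeta$, because $x_{\xi'}\in D_{\delta,\zeta}$. So $\xi\mapsto\alpha_\xi$ injects $c_\delta$ into $y$, which is impossible. ∎

## 5. Proof of Theorem A

Let $\Lambda=(\lambda^+)^N$ and $\mu=|\lambda|$. Since $\Lambda$ is a cardinal, $\Lambda=\mu^+$. Assume toward a contradiction that $\operatorname{cf}\lambda\ne\operatorname{cf}\mu$.

### Step 1. Reductions

Suppose first that $\lambda$ is regular in $N$. We recall Shelah's argument for this case. In $N$, take unbounded sets $t_x\subseteq\lambda$, for $x<\Lambda$, with pairwise bounded intersections. For any $\gamma<\Lambda$, enumerating $\gamma$ in order type at most $\lambda$ shows, in $N$, that the sets $t_x$ with $x<\gamma$ have pairwise disjoint tails.

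Take $b$ from Lemma 4.1, and take $\gamma<\Lambda$ above $\mu$ many $x$ for which $t_x\cap b$ is unbounded. Then $b$ has $\mu$ pairwise disjoint nonempty subsets, although $|b|<\mu$.

So $\lambda$ is singular in $N$. Put $\kappa=\operatorname{cf}^N\lambda$. By Lemma 4.2 in $N$, fix a strongly increasing $\vec f=\langle f_x:x<\Lambda\rangle\in N$. Lemma 4.1, applied to the sets $\operatorname{ran}f_x$, gives $b\subseteq\lambda$ with
$$|b|<\mu\qquad\text{and}\qquad|[b]|=\mu^+ .$$
The set $b$ is unbounded in $\lambda$. It need not belong to $N$.

Lemma 4.3, applied in the ambient universe, gives $\mu^+\le|b|^{+3}$. So $\mu$ is $|b|^+$ or $|b|^{++}$. In either case,
$$\mu=\rho^+\quad\text{for an infinite cardinal }\rho\ge|b| .$$

### Step 2. The pieces

In $N$, form the structure $\mathfrak H=(H(\lambda^{++}),\in,\lhd,\lambda,\vec f\,)$. From now on $\operatorname{Sk}$ refers to this structure. Definability in $\mathfrak H$ is absolute. So $\operatorname{Sk}(p)$ makes sense for every subset $p$ of $\mathfrak H$, and it belongs to $N$ when $p$ does. The structure $\mathfrak H$ agrees with $N$ about the cardinalities and cofinalities of its elements.

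Let $I$ be the set of $N$-cardinals $\nu$ with $\kappa\le\nu<\lambda$. For $\lambda<x<\Lambda$, finite $s\subseteq\lambda$ and $\nu\in I$, put
$$K(x,s,\nu)=\operatorname{Sk}(\{x,\nu\}\cup s\cup\nu),\qquad z(x,s,\nu)=x\cap K(x,s,\nu).$$
These sets belong to $N$ and have size $\nu$ there. Hence $\operatorname{otp}z(x,s,\nu)<(\nu^+)^N<\lambda$.

In this section, call $a\subseteq\lambda$ *$x$-closed* if $b\subseteq a$ and the following hold for every finite $s\subseteq a$:

- **(C1)** $\operatorname{Sk}(\{x\}\cup s)\cap\lambda\subseteq a$.
- **(C2)** $\operatorname{otp}z(x,s,\nu)\in a$ for all $\nu\in a\cap I$.
- **(C3)** $\sup\big(\operatorname{Sk}(\{x\}\cup s\cup b)\cap\sigma\big)\in a$ for all $\sigma\in a$.

For fixed $x$, these conditions ask that $a$ be closed under countably many finitary functions on $\lambda$. The functions are defined in the ambient universe.

Write $\lambda$ as a continuous increasing union $\bigcup_{\delta<\mu}a_\delta$ with $a_0=b$ and $|a_\delta|\le\rho$. Since $\mu$ is regular and uncountable, for each $x$ the set $a_\delta$ is $x$-closed for club many $\delta$. As $|[b]|=\mu^+$, we can fix $a\subseteq\lambda$ and $B\subseteq[b]\setminus(\lambda+1)$ such that
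$$|a|\le\rho,\qquad|B|=\rho^{++},\qquad a\text{ is }x\text{-closed for every }x\in B .$$

For $x\in B$, put
$$\mathcal P_x=\{z(x,s,\nu):s\in[a]^{<\omega},\ \nu\in a\cap I\}.$$
Each $\mathcal P_x$ has size at most $\rho$. We shall verify (R1)–(R3).

Condition (R2) follows from (C2).

For (R1), note that $a\supseteq b$ is unbounded in $\lambda$ and, by (C1), is closed under $\alpha\mapsto|\alpha|^N$. Since $\lambda$ is a limit cardinal of $N$, the set $a\cap I$ is unbounded in $\lambda$. If $e_x:\lambda\to x$ is the $\lhd$-least bijection, then $e_x[\nu]\subseteq z(x,\emptyset,\nu)$ for each $\nu\in I$. So $\bigcup\mathcal P_x=x$.

### Step 3. Verification of (R3)

Let $z=z(x,s,\nu)$, where $x\in B$, $s\in[a]^{<\omega}$ and $\nu\in a\cap I$. Let $v<w$ be in $z\cap B$. Put
$$K=K(x,s,\nu),\qquad M=\operatorname{Sk}(\{w\}\cup(a\cap K)).$$
Then $M\subseteq K$, and (C1) for $w$ gives $M\cap\lambda=a\cap K$.

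Among the sets $A\in M$ with $v\in A\subseteq w$, choose one for which $\tau=|A|^N$ is least. The set $w$ is a candidate, so $\tau\le\lambda$.

**Claim.** $\tau\le\nu$.

*Proof.* Suppose that $\tau>\nu$. Let $\sigma=\operatorname{cf}^N\tau$. Since $\lambda$ is singular in $N$, we have $\sigma<\lambda$, and so $\sigma\in M\cap\lambda=a\cap K$.

Choose an increasing sequence $\langle A_j:j<\sigma\rangle\in M$ with union $A$ and with $|A_j|^N<\tau$ for all $j$. Let $j_0$ be least with $v\in A_{j_0}$. Since $v\in K$, we have $j_0\in K$. If $j\in a\cap K\cap\sigma$, then $A_j\in M$, so $v\notin A_j$ by the minimality of $\tau$. Thus
$$a\cap K\cap\sigma\subseteq j_0 .\tag{$*$}$$

*Case 1: $\sigma>\nu$.* Put $p=\{x,\nu,\sigma\}\cup s$, so that $K=\operatorname{Sk}(p\cup\nu)$. By Lemma 3.1 in $N$, there is $j\in\operatorname{Sk}(p)\cap\sigma$ above $j_0$. Then $j\in K$, and $j\in a$ by (C1) for $x$. This contradicts $(*)$.

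*Case 2: $\sigma\le\nu$.* Now $\sigma\subseteq K$, so $(*)$ says that $a\cap\sigma\subseteq j_0$. Also $\sigma<\tau$, so $\tau$ is an uncountable limit cardinal of $N$. For $j<\sigma$ put
$$U_j=\bigcup\{\operatorname{ran}f_u:u\in A_j\}.$$
Since $\kappa\le\nu<\tau$, we have $|U_j|^N<\tau$.

The increasing sequence $\langle U_j:j<\sigma\rangle$ lies in $M$. So it lies in $\operatorname{Sk}(\{w\}\cup s_0)$ for some finite $s_0\subseteq a\cap K$. Put
$$J=\operatorname{Sk}(\{w\}\cup s_0\cup b)\cap\sigma,\qquad j^*=\sup J .$$
By (C1) for $w$, we have $J\subseteq a\cap\sigma$. So $j^*\le j_0<\sigma$, and in particular $j^*\in K$. By (C3) for $w$, we have $j^*\in a$. Hence $j^*\in M$.

Let $\alpha\in b\cap\operatorname{ran}f_v$. Then $\alpha\in U_{j_0}$. The least $j$ with $\alpha\in U_j$ is definable from $w$, $s_0$ and $\alpha$, so it belongs to $J$. This shows that
$$b\cap\operatorname{ran}f_v\subseteq U_{j^*}.$$
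Since $v\in B\subseteq[b]$, it follows that $v\in[U_{j^*}]$.

The set $A'=A\cap[U_{j^*}]$ therefore contains $v$ and belongs to $M$. In $N$, we have $|U_{j^*}|<\tau$, and $\tau$ is an uncountable limit cardinal. So Lemma 4.3, now applied inside $N$, gives $|A'|^N<\tau$. This contradicts the minimality of $\tau$ and proves the claim. ∎

Choose a finite $s'\subseteq a\cap K$ with $A\in\operatorname{Sk}(\{w\}\cup s')$. By the claim, $K(w,s',\nu)$ contains a surjection from $\nu$ onto $A$, and so it includes $A$. All the generators of $K(w,s',\nu)$ lie in $K$. Therefore
$$v\in z(w,s',\nu)\subseteq K\cap w=z\cap w .$$
We have $z(w,s',\nu)\in\mathcal P_w$. Since $w\in z$,
$$\operatorname{otp}z(w,s',\nu)\le\operatorname{otp}(z\cap w)<\operatorname{otp}z .$$
This proves (R3).

Lemma 2.1 now gives $|B|\le\rho^+$, whereas $|B|=\rho^{++}$. This contradiction proves Theorem A. ∎

## 6. Proofs of the corollaries

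*Proof of Corollary B.* By reflection in $V$, choose $\chi>(\lambda^{++})^V$ such that $N=(V_\chi)^V$ satisfies ZFC\*. Applying Theorem A to $N$ in $W$ gives the first assertion.

Now let $\lambda=\aleph_\omega^V$, and suppose that $(\lambda^+)^V$ is a cardinal of $W$. Then $|\lambda|^W$ is at most $\aleph_\omega^W$ and has countable cofinality in $W$. So it is $\aleph_0$ or $\aleph_\omega^W$. In the first case $\aleph_1^V$ is collapsed and $(\lambda^+)^V=\aleph_1^W$. In the second case $\lambda=\aleph_\omega^W$ remains a cardinal and $(\lambda^+)^V=\aleph_{\omega+1}^W$. ∎

*Proof of Corollary C.* Choose $\chi>\lambda^{++}$ such that $V_\chi$ satisfies ZFC\*. Take Skolem functions for $(V_\chi,\in,\lambda)$, closed under composition, and apply Chang's Conjecture to the functions that they induce on $\lambda^+$. This gives $X\prec V_\chi$ with
$$\lambda\in X,\qquad|X\cap\lambda^+|=\mu^+,\qquad|X\cap\lambda|=\mu .$$

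For each nonzero $x\in X\cap\lambda^+$, the model $X$ contains a surjection from $\lambda$ onto $x$, so $|X\cap x|\le\mu$. Hence $\operatorname{otp}(X\cap\lambda^+)=\mu^+$.

Let $\pi:X\to N$ be the transitive collapse and let $\bar\lambda=\pi(\lambda)$. Then $|\bar\lambda|=\mu$ and $(\bar\lambda^+)^N=\mu^+$. By Theorem A,
$$\operatorname{cf}\mu=\operatorname{cf}\bar\lambda=\operatorname{cf}\big(\pi(\operatorname{cf}\lambda)\big)\le\operatorname{cf}\lambda .$$
If $\operatorname{cf}\lambda\subseteq X$, then $\pi(\operatorname{cf}\lambda)=\operatorname{cf}\lambda$, and equality holds. ∎

**Remark.** The classical proof for $n\ge3$ shows that, in any scale of length $\aleph_{\omega+1}$ on $\aleph_\omega$, almost all points of cofinality at least $\omega_4$ are good. Our proof does not use goodness. It does not decide whether there can be stationarily many bad points of cofinality $\omega_2$ or $\omega_3$.

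## References

[AM] U. Abraham and M. Magidor, *Cardinal arithmetic*, in: Handbook of Set Theory, Springer, 2010, 1149–1227.

[BC] L. Bukovský and E. Copláková-Hartová, *Minimal collapsing extensions of models of ZFC*, Ann. Pure Appl. Logic 46 (1990), 265–298.

[C] J. Cummings, *Collapsing successors of singulars*, Proc. Amer. Math. Soc. 125 (1997), 2703–2709.

[EH1] M. Eskew and Y. Hayut, *On the consistency of local and global versions of Chang's Conjecture*, Trans. Amer. Math. Soc. 370 (2018); arXiv:1607.04904.

[EH2] M. Eskew and Y. Hayut, *Global Chang's Conjecture and singular cardinals*, Eur. J. Math. 7 (2021); arXiv:1812.11768.

[LL] C. Lambie-Hanson and P. B. Larson, *Strongly increasing sequences*, arXiv:2503.06758 (2025).

[LMS] J.-P. Levinski, M. Magidor and S. Shelah, *Chang's conjecture for $\aleph_\omega$*, Israel J. Math. 69 (1990), 161–172.

[SV] A. Sharon and M. Viale, *Some consequences of reflection on the approachability ideal*, Trans. Amer. Math. Soc. 362 (2010), 4201–4212.

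[S1] S. Shelah, *Proper Forcing*, Lecture Notes in Mathematics 940, Springer, 1982.

[S2] S. Shelah, *Cardinal Arithmetic*, Oxford Logic Guides 29, Oxford University Press, 1994.
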